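\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\mathbf e}
\newcommand{\HH}{\mathbf H}
\newcommand{\Fi}{F^{\rm in}}
\newcommand{\Fo}{F^{\rm out}}

\begin{document}
\title[]{Blow-up of smooth Schr\"odinger maps\\ along a vortex filament}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger map equation from $\R^d$ to the sphere, also called the Landau--Lifshitz equation, in the energy supercritical dimensions $d\geq3$. We show that smooth solutions of finite energy can blow up in finite time. The singular set can be any smooth closed embedded curve in $\R^3$, and more generally any compact oriented submanifold of codimension two. The solution concentrates in a thin tube that moves with the binormal velocity. The proof rests on writing perturbations in a moving frame, where the only coefficient that can amplify them has selfsimilar size, although the solution concentrates much faster.
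\end{abstract}

\tableofcontents

\section{Introduction}
This paper deals with the evolution equation
\begin{equation}\label{SM}
u_t=u\wedge\Delta u,\qquad u(t,x)\in\mathbb S^2,\quad x\in\R^d,
\end{equation}
called the Schr\"odinger map equation or the Landau--Lifshitz equation. It describes an isotropic ferromagnet without damping. For $d=1$ it governs the tangent vector of a vortex filament moving by the binormal flow $\gamma_t=\gamma_x\wedge\gamma_{xx}$. In the stereographic coordinate
$$u=\Pi(w)=\frac{(2\Re w,\,2\Im w,\,1-|w|^2)}{1+|w|^2},\qquad w\in\mathbb C\cup\{\infty\},$$
it reads
\begin{equation}\label{stereo}
E(w):=iw_t+\Delta w-\frac{2\bar w}{1+|w|^2}\,\nabla w\cdot\nabla w=0,
\end{equation}
where the dot is complex bilinear. The equation is reversible: $\bar w(T-t)$ is a solution together with $w(t)$.

Let $\e=(0,0,1)$ and $H^\infty=\bigcap_kH^k(\R^d)$. We shall use the following form of the local theory \cite{SSB,DW,McG}. Each map $u_0\in\e+H^\infty$ into $\mathbb S^2$ generates a unique maximal solution $u\in C(I;\e+H^\infty)$. There is $k_0=k_0(d)$ such that $\|u(t)-\e\|_{H^{k_0}}$ is unbounded near any finite endpoint of $I$. The question is whether $I$ can differ from $\R$.

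The conserved energy $\int|\nabla u|^2$ is critical for $d=2$ and supercritical for $d\geq3$. In both cases, solutions that are small in $\dot H^{d/2}$ are global \cite{BIKT}. In the plane, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth equivariant solutions that concentrate a harmonic map at the scale $t/\log^2t$, where $t$ is the remaining time. Perelman \cite{Pe} obtained power rates for solutions of finite regularity. Selfsimilar singular solutions are known for $d=1$ \cite{GRV} and $d=2$ \cite{GSZ}. They have infinite energy, and so do the trivial extensions of planar solutions to $\R^d$.

As far as we know, it has remained open whether data in $\e+H^\infty$ can blow up when $d\geq3$, and in particular in the physical dimension three. With Gilbert damping, singularities do occur for $d=3,4$ \cite{DiWa}, and the harmonic map heat flow can blow up along a circle \cite{DPPW}. Both proofs use dissipation. For the nonlinear Schr\"odinger equation, blow-up on a sphere goes back to \cite{Ra}.

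Our perturbation estimate has a counterpart in the work of Banica and Vega \cite{BV} on the selfsimilar vortex filaments, whose curvature is $a/\sqrt t$. They write perturbations in the parallel frame. After a pseudoconformal transformation the linearized equation becomes
$$iq_t+q_{xx}+\frac{a^2}{2t}(q+\bar q)=0 .$$
Only the term in $\bar q$ can change the $L^2$ norm. Its coefficient has size $1/t$, so it produces at most a power of $t$. A similar mechanism operates in higher dimensions. Around a map $v$, the coefficient of $\bar q$ is half of
$$\Sigma=\psi_1^2+\dots+\psi_d^2,$$
where $\psi_k\in\mathbb C$ is $\partial_kv$ written in a moving frame. For $d=1$ we have $|\Sigma|=|\nabla v|^2$. For $d\geq2$, however, $\Sigma$ vanishes on maps that depend conformally on two variables. So $|\Sigma|\leq C/t$ is compatible with $|\nabla v|^2\gg1/t$. We show that this bound alone lets us pass from a formal solution to a true one, without symmetry or spectral analysis. We then construct a formal solution that satisfies it.

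Let $\Gamma\subset\R^d$ be a nonempty smooth compact oriented submanifold of codimension two, without boundary. Its normal bundle is trivial. We fix a smooth orthonormal normal frame $(n_1,n_2)$ and identify the normal vector $x_1n_1+x_2n_2$ with $x_1+ix_2$. We denote by $\HH(s)$ the mean curvature vector at $s\in\Gamma$. As in \cite{BV}, we place the singularity at $t=0$.

\begin{theorem}\label{main}
Let $d\geq3$, let $\Gamma$ be as above, and put $\lambda_*(t)=t/\log^2t$. There exist $T>0$ and a solution $u\in C((0,T];\e+H^\infty)$ of \eqref{SM} with the following behaviour as $t\to0$.

\noindent
(i) {\bf Blow-up in finite time:}
$$\lambda_*(t)\,\|\nabla u(t)\|_{L^\infty}\longrightarrow2\sqrt2 .$$
Consequently, the solution with initial datum $(u_1,-u_2,u_3)(T)\in\e+H^\infty$ blows up at time $T$.

\noindent
(ii) {\bf Position and shape of the core:} Uniformly in $s\in\Gamma$, and in $C^\infty_{loc}$ with respect to $\eta\in\mathbb C$,
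$$u\big(t,\,s+it\HH(s)+\lambda_*(t)\eta\big)\longrightarrow\Pi(1/\eta).$$

\noindent
(iii) {\bf The trace at time 0:} $u(t)$ converges in $C^\infty_{loc}(\R^d\setminus\Gamma)$ to a continuous map $u^*$. This map equals $\e$ on $\Gamma$ and outside a compact set, and $\nabla u^*\in L^p$ for all $p<\infty$.

\noindent
(iv) {\bf The energy carried by the singularity:} In the sense of measures,
$$|\nabla u(t)|^2dx\ \rightharpoonup\ |\nabla u^*|^2dx+8\pi\,\mathcal H^{d-2}|_\Gamma .$$
\end{theorem}

\begin{remark}
For $d=3$ and a direct frame $(\gamma_s,n_1,n_2)$ we have $i\HH=\gamma_s\wedge\gamma_{ss}$. So (ii) says that the core follows the binormal flow of $\Gamma$, up to an error smaller than its thickness. The scaling $u(\mu^2t,\mu x)$ multiplies the energy by $\mu^{2-d}$, so blow-up occurs at arbitrarily small energy. We make no claim about the stability of these solutions.
\end{remark}

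\begin{remark}
Several ingredients are borrowed. Solving from the singular time around a high order approximation is the method of \cite{KST,Pe}. Moving frames for \eqref{SM} are classical \cite{CSU,McG}. The splitting into inner and outer problems, and the nonlocal equation for the scale, are modelled on the work of D\'avila, del Pino and Wei \cite{DPW} on the heat flow; see also \cite{BHK}, and \cite{WZZ} for the damped planar equation. For solutions of the Gross--Pitaevskii equation built around a binormal flow, see \cite{PJMW}.
\end{remark}

Section \ref{secframe} reduces the theorem to the construction of an approximate solution. Section \ref{seceq} isolates the main part of the equation near $\Gamma$, and Section \ref{seclin} solves the linear problems that it contains. The approximate solution is built in Section \ref{secapp}, and the proof is completed in Section \ref{secend}. The appendix treats the equations for the scale.

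\section{The moving frame}\label{secframe}
\subsection{The equation for a perturbation}
Let $v(t,x)$ be a smooth map into $\mathbb S^2$, not necessarily a solution. Choose locally a direct orthonormal frame $(e_1,e_2,v)$ and identify $\alpha e_1+\beta e_2$ with $\alpha+i\beta$. With $\partial_0=\partial_t$, set
$$\psi_k=\partial_kv,\qquad A_k=\partial_ke_1\cdot e_2,\qquad D_k=\partial_k+iA_k .$$
For $d=1$, the choice $A_1=0$ is the parallel frame of \cite{BV}. Sums below run over $1\leq k\leq d$. We write $D^2=\sum D_k^2$, $|\psi|^2=\sum|\psi_k|^2$, $\Sigma=\sum\psi_k^2$, and
$$f=v_t-v\wedge\Delta v=\psi_0-i\sum D_k\psi_k .$$
The modulus of $\Sigma$ does not depend on the frame. If $v=\Pi(w)$, then
\begin{equation}\label{Sigmaw}
|\Sigma|=\frac{4|\nabla w\cdot\nabla w|}{(1+|w|^2)^2}.
\end{equation}

Let $u$ be a solution of \eqref{SM} close to $v$, and let $q$ be its stereographic coordinate in the frame $(e_1,e_2,v)$. The coordinate of $u$ in the fixed frame is $M(q)$, where $M=M_{t,x}$ is a M\"obius isometry. The Killing fields $\partial_kM/M'$ are
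$$X_k(q)=\tfrac12\psi_k+iA_kq+\tfrac12\bar\psi_kq^2 .$$
Put $\mathcal D_k=\partial_kq+X_k(q)$. Then
$$\partial_k[M(q)]=M'\mathcal D_k,\qquad \partial_k^2[M(q)]=M''\mathcal D_k^2+M'(\partial_k\mathcal D_k+X_k'\mathcal D_k).$$
Since $M$ is an isometry, \eqref{stereo} becomes
$$i\mathcal D_0+\sum(\partial_k\mathcal D_k+X_k'\mathcal D_k)=\frac{2\bar q}{1+|q|^2}\sum\mathcal D_k^2 .$$
Expanding, we get
\begin{equation}\label{qeq}
iD_0q+D^2q+\tfrac12|\psi|^2q-\tfrac12\Sigma\bar q=\mathcal N-\tfrac i2f,
\end{equation}
where
$$\mathcal N=\frac{2\bar q}{1+|q|^2}\sum\mathcal D_k^2-\tfrac12\Sigma\bar q-2q\sum\bar\psi_kD_kq-\tfrac12\bar\Sigma q^3-\tfrac12q^2\Big(i\bar\psi_0+\sum\overline{D_k\psi_k}\Big).$$
Equation \eqref{qeq} is covariant, so it is a global equation for the tangent vector field $q$.

The function $\mathcal N$ vanishes to second order at $(q,Dq)=0$, and it is a polynomial in the $D_kq$. A direct computation gives
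\begin{equation}\label{beta}
\beta_k:=-\frac{\partial\mathcal N}{\partial(D_kq)}=2q\bar\psi_k-\frac{4\bar q\,\mathcal D_k}{1+|q|^2},\qquad \Re\beta_k=\partial_k\log\mu,\qquad \mu=(1+|q|^2)^{-2}.
\end{equation}

\subsection{From approximate to exact solutions}
\begin{prop}\label{exact}
Let $v:(0,t_0]\times\R^d\to\mathbb S^2$ be smooth and equal to $\e$ outside a fixed compact set. Assume that, uniformly in $x$:
\begin{itemize}
\item[(a)] each derivative of $v$ is bounded by some power of $1/t$;
\item[(b)] each derivative of $f$, including $f$ itself, is $O(t^N)$ for every $N$;
\item[(c)] $|\Sigma|\leq C_0/t$.
\end{itemize}
Then there are $T>0$ and a solution $u\in C((0,T];\e+H^\infty)$ of \eqref{SM} such that $\|u(t)-v(t)\|_{H^k}=O(t^N)$ for all $k$ and $N$.
\end{prop}

\begin{proof}
Let $t_n\to0$, and let $u_n$ be the solution with $u_n(t_n)=v(t_n)$. Let $q$ be its coordinate as above. For Sobolev norms we regard $q$ as $\R^3$-valued. Fix an integer $K$ with $2K\geq\max(k_0,d/2+3)$. Constants may depend on $K$ but not on $n$. We argue on an interval where
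\begin{equation}\label{boot}
\|q\|_{W^{2,\infty}}\leq t^M,
\end{equation}
with $M$ to be chosen.

The operator $D^2+\frac12|\psi|^2$ is symmetric. Hence \eqref{qeq} gives
\begin{equation}\label{low}
\frac d{dt}\|q\|_{L^2}\leq\frac{C_0}{2t}\|q\|_{L^2}+Ct^{M-C}\|q\|_{H^1}+O(t^N).
\end{equation}

Next let $q_K=(D^2)^Kq$. The commutators of $(D^2)^K$ with $D_0$, $|\psi|^2$ and $\Sigma$ have order $2K-1$, and by (a) their coefficients are $O(t^{-C})$. Using the Gagliardo--Nirenberg inequalities for $\mathcal N$, we obtain
$$iD_0q_K+D^2q_K+\sum\beta_kD_kq_K+\tfrac12|\psi|^2q_K-\tfrac12\Sigma\bar q_K=\mathcal G,$$
$$\|\mathcal G\|_{L^2}\leq Ct^{-C}\|q\|_{H^{2K-1}}+Ct^{M-C}\|q\|_{H^{2K}}+O(t^N).$$
By \eqref{beta}, the operator $D^2+\sum(\Re\beta_k)D_k$ is symmetric in $L^2(\mu\,dx)$. The terms with $\Im\beta_k$ contribute $\int\sum\partial_k(\mu\Im\beta_k)|q_K|^2$ to the derivative of $\int\mu|q_K|^2$. This coefficient and $\partial_t\mu$ are $O(t^{M-C})$. So $\|\sqrt\mu\,q_K\|_{L^2}$ grows at a rate bounded by $C_0/2t+Ct^{M-C}$, with source $\|\mathcal G\|_{L^2}$.

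Now set
$$\mathcal E=\|\sqrt\mu\,q_K\|_{L^2}+t^{-B}\|q\|_{L^2}.$$
If $B=B(K)$ is large, interpolation gives $\|q\|_{H^{2K}}+t^{-C}\|q\|_{H^{2K-1}}\leq C'\mathcal E$. Take $M\geq B+C$. Together with \eqref{low}, this yields
$$\mathcal E'\leq\frac{C''}t\,\mathcal E+O(t^N),\qquad \mathcal E(t_n)=0 .$$
Therefore $\mathcal E(t)\leq C_Nt^N$ for every $N$. This improves \eqref{boot} on $[t_n,T]$, for some $T>0$ independent of $n$. By the local theory, $u_n$ exists on that interval.

We now know that $\|q\|_{W^{2,\infty}}\leq C_Mt^M$ on $[t_n,T]$ for all $M$. The same computation therefore applies there to every larger $K$. By Arzel\`a--Ascoli, a subsequence of $u_n$ converges smoothly on compact sets to a solution that satisfies the same bounds. The equation then gives continuity in time with values in $\e+H^\infty$.
\end{proof}

\section{The equation near the filament}\label{seceq}
\subsection{Symbols and states}
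Our variables are now $t>0$, $s\in\Gamma$ and $\zeta\in\mathbb C$. The operators $\partial$, $\db$, $\nabla$ and $\Delta=4\partial\db$ act on $\zeta$, and a dot over a letter means $\partial_t$. Fix an irrational $\kappa\in(0,\frac1{12})$. Fix also a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We set
$$r=|\zeta|,\quad L=\log\frac1t,\quad\sigma=t^{\frac12+\kappa},\quad\rho=\sqrt{t+r^2},\quad R=\sqrt{t^2+r^2},\quad\chi_\ell=\chi\Big(\frac{r^2}{\ell^2}\Big).$$
The core will have width about $t$, and the parabolic scale is $\sqrt t$. The radius $\sigma$ separates the inner and the outer problems.

We write $h=\OO_\ell(\omega)$ if $h$ is smooth and, for small $\rho$,
$$|\partial_s^\nu\partial_t^j\nabla^kh|\leq C_{\nu,j,k,\epsilon}\,\rho^{-\epsilon-2j}\ell^{-k}\omega\qquad\text{for all }\nu,j,k\text{ and all }\epsilon>0.$$
We abbreviate $\OO=\OO_R$. For functions of $(t,s)$ alone we take $\rho=\sqrt t$. Logarithms are invisible in this notation. Until \S\ref{subsum}, identities are only required for small $\rho$.

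A {\em state of order} $\alpha\geq0$ is a quadruple $X=(z,c,\xi,\phi)$ of complex functions such that
\begin{gather}
z(t,s),\ c(t,s)=\OO(t^{1+\alpha}),\notag\\
\xi=\OO\big(t^\alpha R^2\min(R,\sigma)\big),\qquad \xi=0\ \text{ for }r^2\geq t/2,\label{xiclass}\\
\phi=\OO(\rho^{2\alpha+1}),\qquad\nabla\phi=\OO_{r+\sigma}(\rho^{2\alpha}).\label{phiclass}
\end{gather}
Here $z$ gives the scale and the phase of the core, $c$ corrects its position, and $\xi$, $\phi$ are the inner and outer corrections.

We shall work near a base state $X_0=(z_0,0,\xi_0,\phi_0)$ of order $0$ with $|z_0|\geq tL^{-3}$. A state $X$ is {\em admissible} if $X-X_0$ has order $\kappa$. A quantity depending on $X$ is said to be $\OO^*(\omega)$ if:
\begin{itemize}
\item it is $\OO(\omega)$ for every admissible $X$;
\item it changes by $\OO(\rho^{2\alpha}\omega)$ when $X$ changes by a state of order $\alpha\geq\kappa$.
\end{itemize}
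By the Leibniz rule, such estimates can be added and multiplied, and they can be inserted in smooth functions of small quantities.

\subsection{Coordinates and ansatz}
Write a point near $\Gamma$ as $s+\mathrm x$, with $\mathrm x=x_1+ix_2$ normal at $s$. The volume density is $1-\HH\cdot\mathrm x+O(|\mathrm x|^2)$. Hence the Laplacian of $\R^d$ and the bilinear form $G(h,k)=\nabla_xh\cdot\nabla_xk$ are
$$\Delta_{\mathrm x}-\HH\cdot\nabla_{\mathrm x}+\mathcal V,\qquad\nabla_{\mathrm x}h\cdot\nabla_{\mathrm x}k+\mathcal B(h,k).$$
Here $\mathcal V$ is a polynomial of degree two in the vector fields $\partial_s$ and $x_j\partial_{x_l}$, and $\mathcal B$ is a bilinear form in the same fields. Both have smooth coefficients.

Given an admissible state, we define $\zeta$ by
\begin{equation}\label{coord}
\mathrm x=\zeta+it\HH(s)+c(t,s)\,\chi_{2\sqrt t}.
\end{equation}
Let $P=i\partial_t+\Delta_{\R^d}$, the time derivative being taken at fixed $x$. For $r^2\leq4t$ we find
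\begin{equation}\label{P}
P=i\partial_t+\Delta-i\dot c\,\partial-(2\bar\HH+i\bar{\dot c})\db+\mathcal V,\qquad G(h,k)=2(\partial h\,\db k+\db h\,\partial k)+\mathcal B(h,k).
\end{equation}
Note that the binormal velocity $i\HH$ has cancelled the term $-\HH\partial$. Now $\mathcal V$ and $\mathcal B$ are built from $\partial_s$, $\zeta_j\partial_{\zeta_l}$ and $t\partial_{\zeta_l}$, with coefficients $\OO^*(1)$. These fields preserve every class $\OO(\omega)$.

For $r^2\geq t$ we have $R\sim\rho$, and the cutoff in \eqref{coord} changes the second order coefficients only by $\OO^*(\rho)$. In this region, therefore, $P-i\partial_t-\Delta$ maps $\OO^*(\omega)$ to $\OO^*(\omega/\rho)$.

Our ansatz is
\begin{equation}\label{ansatz}
w=\phi+\chi_{\sqrt t}\,\frac zZ,\qquad Z=\zeta+g,\qquad g=\frac\xi z .
\end{equation}
We measure its error by
$$F(X)=Z^2E(w).$$
We shall see that $\Pi(w)$ and $F$ are smooth across the zeros of $Z$.

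\subsection{The main part of the error}
Put
$$\lambda=|z|,\qquad m=\lambda^2+r^2,\qquad b=\db\phi|_{\zeta=0},\qquad\LL_\lambda=4m^2\partial\,m^{-2}\db=\Delta-\frac{8\bar\zeta}m\db .$$
We define
\begin{align*}
\Fo&=\zeta^2(i\partial_t+\Delta)\Big(\phi+\chi_{\sqrt t}\,\frac z\zeta\Big)-i\dot z\zeta\chi_\sigma,\\
\Fi&=\chi_\sigma\Big(i\dot z\zeta+iz\dot c+\frac{8\lambda^2b\,\zeta}m\Big)-\LL_\lambda\xi .
\end{align*}
The first expression is computed for $\zeta\neq0$ and extends smoothly. Both are $\OO^*(R)$.

\begin{lemma}\label{remainder}
We have $F=\Fo+\Fi+\OO^*(\rho^{2\kappa}R)$.
\end{lemma}

\begin{proof}
For $r^2\geq t$ we have $Z=\zeta$, $\Fi=0$ and $w=\OO^*(\rho)$. Thus $E(w)=(i\partial_t+\Delta)w+\OO^*(1)$, which is enough.

Let now $r^2\leq t$. Set $Y=Z/z$, $S=1+\phi Y$ and $\Theta=|Y|^2+|S|^2$, so that $w=S/Y$. Substitution in \eqref{stereo} gives
\begin{equation}\label{Fformula}
F=Z^2P\phi-z^2PY+\frac{2z^2}\Theta\Big[(\bar Y+\phi\bar S)\,G(Y,Y)+2Y\bar S\,G(\phi,Y)-Y^3\bar S\,G(\phi,\phi)\Big].
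\end{equation}
In this region $t\leq R\leq2\sqrt t$, and the definitions give
\begin{gather*}
z^{\pm1}=\OO^*(t^{\pm1}),\quad g=\OO^*(t^\kappa R),\quad Y=\OO^*(R/t),\quad\db Y=\OO^*(R^2/t^2),\\
\phi=\OO^*(\sqrt t),\quad\nabla\phi=\OO^*(1),\quad\db\phi-b=\OO^*(R/\sigma),\quad S-1=\OO^*(R/\sqrt t).
\end{gather*}
In particular,
\begin{equation}\label{Theta}
\lambda^2\Theta=m\,(1+\OO^*(t^\kappa)).
\end{equation}
So $\Theta$ does not vanish for small $t$, which proves the smoothness claimed above.

We now go through \eqref{Fformula} using \eqref{P}, and write $\equiv$ for equality modulo $\OO^*(t^\kappa R)$. Since $(i\partial_t+\Delta)\phi=\OO^*(1/R)$ and $(P-i\partial_t-\Delta)\phi=\OO^*(1)$,
$$Z^2P\phi\equiv\zeta^2(i\partial_t+\Delta)\phi .$$
Since $z^2\partial_t(g/z)\equiv0$, $z\nabla g=\OO^*(t^{1+\kappa})$ and $z^2\mathcal VY=\OO^*(tR)$,
$$-z^2PY\equiv i\dot z\zeta+iz\dot c-\Delta\xi .$$
In the last term of \eqref{Fformula}, the contributions of $\mathcal B$, of $\partial\phi\,\db Y$ and of $\partial\phi\,\db\phi$ are $\OO^*(tR)$. Two terms remain. The first is
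$$\frac{8z^2}\Theta(\bar Y+\phi\bar S)\,\partial Y\,\db Y\equiv\frac{8\bar\zeta}m\db\xi,$$
because it has size $R$ and each factor is replaced with a relative error $\OO^*(t^\kappa)$. The second is
$$\frac{8z^2}\Theta\,Y\bar S\,\db\phi\,\partial Y\equiv\frac{8\lambda^2b\,\zeta}m .$$
Indeed it has size $t^2/R$, and replacing $\bar S$ by $1$ and $\db\phi$ by $b$ costs $\OO^*(t^2/\sigma)\equiv0$. Finally, $(1-\chi_\sigma)(iz\dot c+8\lambda^2b\zeta/m)$ is $\OO^*(t)$ and is supported in $r\geq\sigma$, so it is $\equiv0$.
\end{proof}

The operator $\LL_\lambda$ has two obstructions, which we measure by the moments
$$M_j^\lambda(h)=\int_{\mathbb C}\frac{\bar\zeta^jh}{m^2}\,dA,\qquad j=0,1 .$$
If $h=\OO(t^\alpha R)$ is supported in $r^2\leq t$, then $M_j^\lambda(h)=\OO(t^{\alpha+j-1})$. Both moments of $\LL_\lambda\xi$ vanish, since the integrand is $\partial$ of a compactly supported function.

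Define the constant $C_\chi$ by
$$\int_0^\infty\frac{u\,\chi(\delta u)}{(1+u)^2}\,du=\log\frac1\delta+C_\chi+O(\delta).$$
The error is a smooth function of $\delta$, as one sees by applying $\delta\partial_\delta$. We put
$$\Lambda[z]=\log\frac{\sigma^2}{|z|^2}+C_\chi .$$
Integrating in polar coordinates, with $\delta=\lambda^2/\sigma^2=\OO^*(t^{1-2\kappa})$, we obtain
\begin{equation}\label{moments}
M_0^\lambda(\Fi)=\frac{i\pi\dot c}{\bar z}+\OO^*(t^{\kappa-1}),\qquad M_1^\lambda(\Fi)=\pi\big(i\Lambda[z]\dot z+4b\big)+\OO^*(t^\kappa).
\end{equation}

\section{The linear problems}\label{seclin}
In this section $s$ is only a parameter. Derivatives in $s$ are estimated in the same way as the functions themselves.

\subsection{The outer problem}
We integrate from later times. This avoids the oscillating tails that a singularity at $t=0$ would otherwise emit.

\begin{lemma}\label{outer}
Let $\alpha\geq0$ and $h=\OO_{r+\sigma}\big(\rho^{2\alpha}(r+\sigma)^{-1}\big)$. There is $\phi$ satisfying \eqref{phiclass} and $(i\partial_t+\Delta)\phi=h$.
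\end{lemma}

\begin{proof}
Cut off $h$ away from $\rho=0$, and write $h=\sum_{k\geq0}h_k$ with $h_k$ supported where $\rho\sim2^{-k}$. Set
$$\tilde h_k(t,\zeta)=2^{(2\alpha-1)k}h_k(4^{-k}t,2^{-k}\zeta),\qquad\tilde\phi_k(t)=i\int_t^\infty e^{i(t-\tau)\Delta}\tilde h_k(\tau)\,d\tau .$$
Then $(i\partial_t+\Delta)\tilde\phi_k=\tilde h_k$ for $t\geq0$, and $\tilde\phi_k=0$ for $t\geq C$. In this proof $\lesssim$ allows a factor $C_\epsilon2^{\epsilon k}$ for any $\epsilon>0$, and $\ell=r+2^{-2\kappa k}$.

We have $|\partial_t^j\nabla^l\tilde h_k|\lesssim\ell^{-1-l}$, so $\|\partial_t^j\tilde h_k\|_{L^2}\lesssim1$. Time derivatives commute with the integral. Hence $\|\partial_t^j\tilde\phi_k\|_{L^2}\lesssim1$, and the equation gives $\|\partial_t^j\tilde\phi_k\|_{H^2}\lesssim1$. Apply the same argument to the product of $\tilde\phi_k$ with a monomial in $\zeta,\bar\zeta$. By induction on the degree, these bounds hold with any polynomial weight.

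Next we use $H^2\subset W^{1,2/\epsilon}$ and interior estimates for
$$\Delta\,\partial_t^j\tilde\phi_k=\partial_t^j\tilde h_k-i\partial_t^{j+1}\tilde\phi_k$$
on discs of radius comparable to $\min(\ell,1)$. For every $N$ they give
$$|\partial_t^j\tilde\phi_k|\lesssim(1+r)^{-N},\qquad|\partial_t^j\nabla^{l+1}\tilde\phi_k|\lesssim\ell^{-l}(1+r)^{-N}.$$
Near $(t,\zeta)=(0,0)$ the source vanishes, and there all derivatives of $\tilde\phi_k$ are $\lesssim1$.

Give $t$ degree two and $\zeta$ degree one, and let $n'$ be the largest integer smaller than $2\alpha+1$. The Taylor polynomial $p_k$ of $\tilde\phi_k$ at $(0,0)$, of degree $n'$, solves the free equation. We set
$$\phi(t,\zeta)=\sum_k2^{-(2\alpha+1)k}(\tilde\phi_k-p_k)(4^kt,2^k\zeta).$$
The $k$-th term is $\lesssim2^{-(2\alpha+1)k}(2^k\rho)^{n'+1}$ when $2^k\rho\ll1$, and $\lesssim2^{-(2\alpha+1)k}(2^k\rho)^{n'}$ when $2^k\rho\gg1$. In these two ranges $\nabla$ and $\partial_t$ cost at most $\rho^{-1}$ and $\rho^{-2}$. Since $n'<2\alpha+1\leq n'+1$, the series is dominated by the terms with $2^k\rho\sim1$. This gives \eqref{phiclass}.
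\end{proof}

\subsection{The field generated by the core}
Let
$$\hat\chi(\omega)=-\int e^{-iu\omega/4}\chi'(u)\,du,\qquad K(t,\tau)=\frac1{\tau-t}\,\hat\chi\Big(\frac{\sigma(\tau)^2}{\tau-t}\Big)\quad(\tau>t).$$
The function $\hat\chi$ is in the Schwartz class, and $\hat\chi(0)=1$. For an integer $n\geq0$ define
\begin{equation}\label{Kn}
\KK_ny(t)=\int_0^\infty\Big[\mathbf 1_{\tau>t}\,K(t,\tau)-\sum_{j\leq n}\frac{t^j}{j!}\,\partial_t^jK(0,\tau)\Big]y(\tau)\,d\tau .
\end{equation}

\begin{lemma}\label{field}
Let $y=\OO(t^\alpha)$ be smooth for $t>0$ and supported in $t\leq\frac12$, and let $z=\int_0^ty$. Assume either that $n<\alpha<n+1$, or that $\alpha=n=0$, $|y|\leq CL^{-2}$ and $y$ is independent of $s$. Then there is $\phi$ satisfying \eqref{phiclass} such that
$$\Fo(z,\phi)=0,\qquad\db\phi|_{\zeta=0}=\frac i4\,\KK_ny+\OO(t^{\alpha+1}).$$
\end{lemma}

\begin{proof}
Replace $z$ by $\chi(t)z$, and write its derivative as $y+y_1$, with $y_1$ supported in $[1,2]$. The equation $\Fo=0$ reads
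$$(i\partial_t+\Delta)\phi=\frac{i\dot z\chi_\sigma}\zeta-(i\partial_t+\Delta)\frac{\chi_{\sqrt t}\,z}\zeta .$$
For small $t$ the right-hand side is supported in $\sigma\leq r\leq\sqrt{2t}$, and it satisfies the hypothesis of Lemma \ref{outer}. In the proof of that lemma we use the decomposition induced by a dyadic partition $z=\sum z_k$ in time.

Let $\phi_k$ be the solution associated with $z_k$, before its Taylor polynomial is subtracted. Put $\Psi_k=\phi_k-(1-\chi_{\sqrt t})z_k/\zeta$. Then $\db\Psi_k$ is in $L^2$, vanishes for large $t$, and solves
$$(i\partial_t+\Delta)\db\Psi_k=-i\dot z_k\,\db\frac{1-\chi_\sigma}\zeta=i\dot z_k\,\sigma^{-2}\chi'(r^2/\sigma^2).$$
The explicit kernel of $e^{it\Delta}$ gives
$$\db\phi_k(t,0)=\frac i4\int_t^\infty K(t,\tau)\dot z_k(\tau)\,d\tau .$$
Subtracting $p_k$ removes the Taylor terms $t^j$ with $j<\alpha$ from this trace. If $\alpha>0$, summation in $k$ gives the trace $\frac i4\KK_n(y+y_1)$. If $\alpha=0$, we reach the same trace by adding to $\phi$ a constant multiple of $\bar\zeta$.

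Finally, $\KK_ny_1$ is smooth near $t=0$ and is $O(t^{n+1})$. We cancel its leading term by adding to $\phi$ a multiple of the polynomial $e^{it\Delta}(\bar\zeta r^{2n+2})$. This polynomial satisfies \eqref{phiclass}, and its trace is a nonzero multiple of $t^{n+1}$.
\end{proof}

\subsection{The inner problem}
\begin{lemma}\label{inner}
Let $\lambda=|z_0|$, and let $h=\OO(t^\alpha R)$ be supported in $r\leq2\sigma$. Assume that $M_j^\lambda(h)=\OO(t^{\alpha+\kappa+j-1})$ for $j=0,1$. Then there is $\xi$ satisfying \eqref{xiclass} such that
$$\LL_\lambda\xi=h+\OO(t^{\alpha+\kappa}R).$$
\end{lemma}

\begin{proof}
Subtract from $h$ multiples of $\lambda\chi_\lambda$ and $\zeta\chi_\lambda$, with coefficients $\OO(t^{\alpha+\kappa})$, so that both moments vanish. With primes denoting evaluation at $\zeta'$, set
$$\theta(\zeta)=\frac1{4\pi}\int\frac{h'}{m'^2\,(\bar\zeta-\bar\zeta')}\,dA' .$$
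Then $4\partial\theta=h/m^2$. In this proof $\lesssim$ allows a factor $C_\epsilon t^{-\epsilon}$.

For $r\leq t$ we have directly $|\theta|\lesssim t^{\alpha-2}$. For $r\geq t$, the vanishing of the moments lets us multiply the kernel by $(\bar\zeta'/\bar\zeta)^2$. Thus
$$|\theta|\lesssim\frac{t^\alpha}{r^2}\int_{r'\leq2\sigma}\frac{dA'}{r'\,|\zeta-\zeta'|}\lesssim\frac{t^\alpha}{r^2}\min\Big(1,\frac\sigma r\Big).$$
In both cases $|m^2\theta|\lesssim t^\alpha R\min(R,\sigma)$. Now let
$$\tilde\xi(\zeta)=\frac1\pi\int\frac{m'^2\theta'}{\zeta-\zeta'}\Big[\chi_t(\zeta')+\big(1-\chi_t(\zeta')\big)\frac{\zeta^3}{\zeta'^3}\Big]dA' ,$$
where $\chi_t(\zeta')=\chi(r'^2/t^2)$. The kernel differs from the Cauchy kernel by a polynomial in $\zeta$. So $\db\tilde\xi=m^2\theta$ and $\LL_\lambda\tilde\xi=h$. Splitting the integral into $r'\leq2R$ and $r'\geq2R$, we get $|\tilde\xi|\lesssim t^\alpha R^2\min(R,\sigma)$ for $r^2\leq4t$.

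Time derivatives of $h/m^2$ also have vanishing integrals against $1$ and $\bar\zeta$, so the same argument bounds the time derivatives of $\tilde\xi$. Space derivatives follow from interior estimates for $\partial$ and $\db$ on discs of radius $R/2$.

Take $\xi=\chi_{\sqrt t/2}\,\tilde\xi$. The cutoff produces an error $\OO(t^\alpha\sigma)$ supported where $r\sim\sqrt t$, and this is $\OO(t^{\alpha+\kappa}R)$.
\end{proof}

\section{The approximate solution}\label{secapp}
\subsection{The leading order}
Lemma \ref{scale0} in the appendix provides a function $y_0(t)$ such that, with $z_0=\int_0^ty_0$,
\begin{equation}\label{y0}
\Lambda[z_0]\,y_0+\KK_0y_0=0,\qquad y_0=L^{-2}(1+o(1)),\qquad z_0=tL^{-2}(1+o(1)).
\end{equation}
Let $\phi_0$ be given by Lemma \ref{field}, and write $\lambda_0$, $m_0$, $b_0$ for the associated quantities. Consider
$$h_0=\chi_\sigma\,\zeta\Big(iy_0+\frac{8\lambda_0^2b_0}{m_0}\Big).$$
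Its moment $M_0^{\lambda_0}$ vanishes by symmetry. By \eqref{moments} and \eqref{y0}, $M_1^{\lambda_0}(h_0)=\OO(t^\kappa)$. Lemma \ref{inner} with $\alpha=0$ then gives $\xi_0$, and this defines the base state $X_0=(z_0,0,\xi_0,\phi_0)$.

We have $\Fo(X_0)=0$ and $\Fi(X_0)=\OO(t^\kappa R)$. By Lemma \ref{remainder},
\begin{equation}\label{start}
F(X_0)=\OO(\rho^{2\kappa}R).
\end{equation}
Since $\Fi=\OO^*(R)$, we also have
\begin{equation}\label{Fsmall}
\Fi(X)=\OO(t^\kappa R)\qquad\text{for every admissible }X.
\end{equation}

We shall need one explicit formula. For $h=\zeta\,h_1(r^2)$, the function $\theta$ in the proof of Lemma \ref{inner} is
$$\theta=\frac1{4\bar\zeta^2}\int_0^{r^2}\frac{u\,h_1(u)}{(\lambda^2+u)^2}\,du,$$
because this is the solution of $4\partial\theta=h/m^2$ that tends to zero at infinity. Moreover,
$$\int_0^{r^2}\frac{2\lambda^2u}{(\lambda^2+u)^3}\,du=\frac{r^4}{m^2}.$$
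Hence, for $r\leq\sigma$,
\begin{equation}\label{screen}
\zeta^2b_0-\db\xi_0=-\frac{iy_0\,m_0^2}{4\bar\zeta^2}\int_0^{r^2}\frac{u\,du}{(\lambda_0^2+u)^2}+\OO(t^\kappa R^2).
\end{equation}
The coefficient $b_0$, which has size $L|y_0|$, has cancelled on the right. This cancellation will give condition (c).

\subsection{The corrections}
\begin{lemma}\label{step}
Let $\alpha$ be a positive integer multiple of $\kappa$. Let $X$ be admissible with $F(X)=\OO(\rho^{2\alpha}R)$. Then there is $X'$ such that $X'-X$ has order $\alpha$ and $F(X')=\OO(\rho^{2\alpha+2\kappa}R)$.
\end{lemma}

\begin{proof}
We call a term negligible if it is $\OO(\rho^{2\alpha+2\kappa}R)$. We shall add three increments of order $\alpha$. By Lemma \ref{remainder}, we only have to follow their effect on $\Fo+\Fi$.

{\em The outer correction.} Apply Lemma \ref{outer} to $-(1-\chi_\sigma)F/\zeta^2$, and add the solution to $\phi$. This subtracts $(1-\chi_\sigma)F$ from $\Fo$. It changes $\Fi$ only through $b$, by a term $\OO(t^\alpha R)$ supported in $r\leq2\sigma$. So, up to negligible terms, the error is now a function $h=\OO(t^\alpha R)$ supported in $r\leq2\sigma$.

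{\em The scale and the position.} Since $\kappa$ is irrational, there is an integer $n$ with $n<\alpha<n+1$. For $y=\OO(t^\alpha)$ to be chosen, add $\delta z=\int_0^ty$ to $z$, and add to $\phi$ the function given by Lemma \ref{field}. Add also $\delta c=\OO(t^{1+\alpha})$ to $c$. This leaves $\Fo$ unchanged.

Let $\tilde h=\OO(t^\alpha R)$ be the change of $\Fi$. Its only part outside $r\leq2\sigma$ comes from the change of $\lambda$ in $\LL_\lambda\xi$. That term is $\OO(t^{\alpha+2}/R)$, so it is negligible for $r\geq\sigma$.

We compare $M_j^{\lambda_0}(\tilde h)$ with the change of $M_j^\lambda(\Fi)$. Two effects separate them. The first is the use of $\lambda_0$ instead of the new $\lambda$ in the moment of $\tilde h$, and these differ by a factor $1+\OO(t^\kappa)$. The second is the change of $\lambda$, by a factor $1+\OO(t^\alpha)$, in the moment of the old $\Fi$, which satisfies \eqref{Fsmall}. Both effects are $\OO(t^{\alpha+\kappa+j-1})$. Linearizing \eqref{moments} at $X_0$, we therefore get
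\begin{align*}
M_0^{\lambda_0}(\tilde h)&=\frac{i\pi\,\partial_t\delta c}{\bar z_0}+\OO(t^{\alpha+\kappa-1}),\\
M_1^{\lambda_0}(\tilde h)&=i\pi\Big(\Lambda[z_0]\,y+\KK_ny-2y_0\Re\frac{\delta z}{z_0}\Big)+\OO(t^{\alpha+\kappa}).
\end{align*}
We choose $\delta c$ by integration from $t=0$, so that the first main term equals $-M_0^{\lambda_0}(h)$. We choose $y$ by Lemma \ref{scale1}, so that the second equals $-M_1^{\lambda_0}(h)$. Up to negligible terms, the error now satisfies the hypotheses of Lemma \ref{inner}.

{\em The inner correction.} Add to $\xi$ the function $\delta\xi$ given by that lemma. This subtracts $\LL_\lambda\delta\xi$ from $\Fi$. Since $(\LL_\lambda-\LL_{\lambda_0})\delta\xi$ is negligible, so is the resulting error.
\end{proof}

\subsection{Summation, and the error at time 0}\label{subsum}
Starting from \eqref{start}, Lemma \ref{step} gives admissible states $X_j$. Both $X_{j+1}-X_j$ and $F(X_j)$ have order $(j+1)\kappa$. We sum the increments by Borel's method.

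Multiply the components $z,c,\xi$ of the $j$-th increment by $\chi(t/t_j)$, and its component $\phi$ by $\chi(\rho^2/t_j)$. These cutoffs satisfy the symbol bounds uniformly in $t_j$. Take $t_j$ so small that the first $j$ seminorms of order $j\kappa/2$ of the result are below $2^{-j}$. The series then converges to an admissible state $X$, and $X-X_j$ has order $(j+1)\kappa$ for each $j$. Since $F=\OO^*(R)$,
\begin{equation}\label{flat}
F(X)=\OO(\rho^N)\qquad\text{for every }N.
\end{equation}

Cut off $\phi$ outside a small tubular neighbourhood of $\Gamma$, and extend $w$ by zero to $(0,t_0]\times\R^d$. By \eqref{phiclass}, $w$ is smooth up to $t=0$ away from $\Gamma$. Its derivatives at $t=0$ grow at most like powers of $1/\operatorname{dist}(x,\Gamma)$. By \eqref{flat}, the Taylor coefficients $E_j(x)$ of $E(w)$ at $t=0$ are smooth, compactly supported, and vanish to infinite order on $\Gamma$.

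We remove them by a correction $w^\flat\sim\sum_{j\geq1}t^jw_j(x)$. The coefficient of $t^j$ in $E(w+w^\flat)$ is $i(j+1)w_{j+1}+E_j$, plus terms that each contain a factor $\partial_x^\nu w_l$ or $\partial_x^\nu\bar w_l$ with $l\leq j$. Setting these coefficients equal to zero determines the $w_j$ recursively. They are smooth, vanish to infinite order on $\Gamma$, and are supported in a fixed compact set.

Borel's lemma gives a smooth compactly supported $w^\flat$ with this expansion. It is $\OO(\rho^N)$ for every $N$. So adding it to $\phi$ preserves admissibility and \eqref{flat}. We keep the notation $X$, $w$ for the result, and we set $v=\Pi(w)$.

\begin{lemma}\label{ab}
For $t_0$ small, $v$ satisfies conditions (a) and (b) of Proposition \ref{exact}.
\end{lemma}

\begin{proof}
For $r^2\leq t$ we have $w=S/Y$ with $|Y|^2+|S|^2\geq\frac12$, by \eqref{Theta}. So $v$ is smooth, and (a) follows from the symbol bounds.

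In the chart $w$, the error $v_t-v\wedge\Delta v$ is $-iF/(zY)^2$. In the chart $1/w$ it is $iF/(zS)^2$. Hence \eqref{flat} gives (b) where $\operatorname{dist}(x,\Gamma)\leq4\sqrt t$. At any other point $(t,x)$, each derivative of the error is uniformly bounded on $[0,t]\times\{x\}$ and vanishes at time $0$. Taylor's formula in $t$ then gives (b).
\end{proof}

\section{The structure of the singularity}\label{secend}
It remains to check that the coupling $\Sigma$ has selfsimilar size. No logarithmic loss is allowed here.

\begin{prop}\label{condc}
For every $\epsilon>0$, as $t\to0$,
\begin{equation}\label{grad}
|\nabla_xv|=\frac{2\sqrt2\,\lambda}m(1+o(1))+O(t^{-\epsilon})\quad\text{if }r^2\leq t,\qquad|\nabla_xv|=O(\rho^{-\epsilon})\quad\text{if }r^2\geq t .
\end{equation}
Moreover, $|\Sigma|\leq C_0/t$.
\end{prop}

\begin{proof}
For $r^2\geq t$ we have $w=\OO(\rho)$, and both claims follow. Let $r^2\leq t$. For any vector field $V$,
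$$\frac{|Vw|}{1+|w|^2}=\frac{|Z^2V\phi-z^2VY|}{\lambda^2\Theta}.$$
By \eqref{Theta}, this is $O(t^{-\epsilon})$ for $V=\db$ and for the fields appearing in $\mathcal B$. For $V=\partial$ it equals $\frac\lambda m(1+o(1))+O(t^{-\epsilon})$. This proves \eqref{grad}. With \eqref{Sigmaw} and \eqref{P}, it also gives
$$|\Sigma|\leq C\,\frac\lambda{m^2}\,\big|Z^2\db\phi-\db\xi\big|+O(t^{-\epsilon}).$$

If $r\geq t^{3/4}$, the right-hand side is $O(t^{-1/2-\epsilon})$. If $r\leq t^{3/4}$, then $\db\phi-b=\OO(R/\sigma)=\OO(t^\kappa)$. Since $X$ is admissible,
$$Z^2\db\phi-\db\xi=\zeta^2b_0-\db\xi_0+\OO(t^\kappa R^2).$$
The integrand in \eqref{screen} is at most $1/(4\lambda_0^2)$. Therefore
$$|\Sigma|\leq C\,\frac\lambda{m^2}\,\frac{|y_0|\,m_0^2}{\lambda_0^2}+O(t^{\kappa-1-\epsilon})\leq\frac{C_0}t,$$
because $|y_0|/\lambda_0=(1+o(1))/t$ by \eqref{y0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
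By Lemma \ref{ab} and Proposition \ref{condc}, Proposition \ref{exact} applies. It gives a solution $u$ with $u-v=O(t^N)$ in every $H^k$. So it is enough to prove (i)--(iv) for $v$.

We have $z/\lambda_*\to1$ uniformly in $s$, so (i) follows from \eqref{grad}. The last statement of (i) follows by reversing time.

For (ii), recall that $c=\OO(t^{1+\kappa})=o(\lambda_*)$, $g=\OO(t^\kappa R)$ and $\phi=\OO(\rho)$. Then \eqref{coord} and \eqref{ansatz} give the convergence.

For (iii), take $u^*=\Pi(\phi|_{t=0})$ and use \eqref{phiclass}.

For (iv), apply dominated convergence on $\{r^2\geq t\}$. On $\{r^2\leq t\}$, use \eqref{grad} together with $\int_{\mathbb C}8\lambda^2m^{-2}dA=8\pi$.
\end{proof}

\section{Appendix: the evolution of the scale}
\subsection{Bounds for the operators $\KK_n$}
Let $y$ be supported in $\tau\leq\frac12$, and let $t$ be small. We split the integral \eqref{Kn} into three parts.

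First, for $t<\tau<2t$, we use $\hat\chi(\omega)=1+O(\omega)$ when $\omega\leq1$, and the decay of $\hat\chi$ when $\omega\geq1$. Since $\log(t/\sigma^2)=2\kappa L$,
$$\int_t^{2t}K\,d\tau=2\kappa L+O(1),\qquad\int_t^{2t}|K|\,d\tau=2\kappa L+O(1),\qquad|K|\leq\frac1{\tau-t}.$$
Second, for $\tau\geq2t$, the bracket in \eqref{Kn} is a Taylor remainder, of size $O(t^{n+1}\tau^{-n-2})$. Third, for $\tau\leq2t$, the Taylor terms are $O(t^n\tau^{-n-1})$, and $K(0,\tau)=\tau^{-1}(1+O(\tau^{2\kappa}))$.

These bounds give
\begin{align}
|y|\leq t^\beta,\ \ n<\beta<n+1&\quad\Longrightarrow\quad|\KK_ny|\leq(2\kappa L+C)\,t^\beta,\label{Kpower}\\
|y|\leq L^{-\beta},\ \ \beta>1&\quad\Longrightarrow\quad|\KK_0y|\leq\Big(2\kappa+\frac1{\beta-1}\Big)L^{1-\beta}+CL^{-\beta},\label{Klog}
\end{align}
with $C$ locally uniform in $\beta$. For $y_*=\chi(4t)L^{-2}$ they give
\begin{equation}\label{Kstar}
\KK_0y_*=-(1-2\kappa)L^{-1}+O(L^{-2}).
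\end{equation}

Finally, the change of variable $\tau=tu$ shows that
\begin{equation}\label{comm}
t\partial_t\,\KK_ny=\KK_n(t\partial_ty)+\KK_n'y,
\end{equation}
where $\KK_n'$ is defined like $\KK_n$ with $\hat\chi$ replaced by $2\kappa\omega\hat\chi'(\omega)$. This Schwartz function vanishes at $0$. Hence $\KK_n'$ satisfies \eqref{Kpower}, and $\KK_0'$ satisfies \eqref{Klog}, with only the term containing $C$ on the right. The same holds for the iterated commutators.

\subsection{The nonlinear equation}
\begin{lemma}\label{scale0}
There is $y_0(t)=\OO(1)$, smooth for $t>0$ and supported in $t\leq\frac12$, that satisfies \eqref{y0} for small $t$.
\end{lemma}

\begin{proof}
We look for $y_0=y_*+\tilde y$, with $\tilde y$ supported in $t\leq2t_1$ and in the unit ball of the norm $\|\tilde y\|=\sup L^{5/2}|\tilde y|$. Then
$$z=\int_0^t(y_*+\tilde y)=tL^{-2}(1+O(L^{-1/2})),\qquad\Lambda[z]=(1-2\kappa)L+O(\log L).$$
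Consider the map
$$\mathcal T\tilde y=-\chi(t/t_1)\Big(y_*+\frac{\KK_0y_*}{\Lambda[z]}+\frac{\KK_0\tilde y}{\Lambda[z]}\Big).$$
By \eqref{Kstar}, the first two terms in the parenthesis add up to $O(L^{-3}\log L)$. By \eqref{Klog}, the map $\tilde y\mapsto\chi(t/t_1)\KK_0\tilde y/\Lambda$ has norm at most
$$\frac{2\kappa+\frac23}{1-2\kappa}+o(1)\qquad(t_1\to0).$$
This is less than $1$ because $\kappa<\frac1{12}$. A change $\delta\tilde y$ modifies $\Lambda[z]$ by $O(L^{-1/2}\|\delta\tilde y\|)$, which contributes only $O(L^{-7/2}\|\delta\tilde y\|)$ to $\mathcal T\tilde y$. So $\mathcal T$ is a contraction of the unit ball for $t_1$ small. Its fixed point solves \eqref{y0} for $t\leq t_1$.

For the derivatives, apply $(t\partial_t)^j$ to the iteration $\tilde y\mapsto\mathcal T\tilde y$, started at $0$. By \eqref{comm}, the only term containing $j$ derivatives of $\tilde y$ is
$$-\chi(t/t_1)\,\Lambda^{-1}\KK_0(t\partial_t)^j\tilde y,$$
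and it has the contraction constant found above. Indeed, $(t\partial_t)^j\Lambda$ involves at most $j-1$ derivatives of $\tilde y$, and it is bounded in terms of their norms. All other terms are $O(L^{-5/2})$, with constants that depend only on lower derivatives. By induction on $j$, the iterates are bounded in each norm $\|(t\partial_t)^j\,\cdot\,\|$, and so is their limit.
\end{proof}

\subsection{The linearized equation}
\begin{lemma}\label{scale1}
Let $n<\alpha<n+1$ and $h(t,s)=\OO(t^\alpha)$. There is $y=\OO(t^\alpha)$, smooth for $t>0$ and supported in $t\leq\frac12$, such that for small $t$
$$\Lambda[z_0]\,y+\KK_ny-2y_0\,\Re\Big(\frac1{z_0}\int_0^ty\Big)=h .$$
\end{lemma}

\begin{proof}
We solve
$$y=\frac{\chi(t/t_1)}{\Lambda[z_0]}\Big(h-\KK_ny+2y_0\,\Re\Big(\frac1{z_0}\int_0^ty\Big)\Big)$$
by iteration in the norm $\sup t^{-\beta}|y|$, where $\frac{n+\alpha}2\leq\beta<\alpha$. We have $|y_0/z_0|\leq C/t$. By \eqref{Kpower}, the linear part of the map has norm at most $\frac{2\kappa}{1-2\kappa}+o(1)$ as $t_1\to0$, uniformly in $\beta$. So a single small $t_1$ works for all these $\beta$, and the iterates converge to the same $y$.

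Derivatives in $s$ commute with the equation, because $z_0$ does not depend on $s$. The derivatives $(t\partial_t)^j$ are bounded by \eqref{comm} and induction on $j$, as in Lemma \ref{scale0}.
\end{proof}

\end{document}
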